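\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{{\rm GL}}
\newcommand{\wG}{\widetilde{G}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title{On Rankin--Selberg $L$-functions for coverings of $\GL_r(D)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $D$ be a central division algebra over a totally imaginary number field. We study the coverings of $\GL_r(D)$ which are obtained by restriction from coverings of symplectic groups. We prove that the Rankin--Selberg $L$-function of two distinct genuine cuspidal representations is entire, we locate its poles when the two representations coincide, and we prove a functional equation whose local factors are determined by the Plancherel measures. We also prove strong multiplicity one, and the integrality of the cuspidal reducibility points in every residual characteristic. There is no condition on the degree of the cover, on the ranks or on the local components. The proofs use constant terms of Eisenstein series and a large sieve inequality. Whittaker models play no role.
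\end{abstract}

\section{Introduction}

Let $F$ be a totally imaginary number field containing the $m^{th}$ roots of unity and let $D$ be a central division algebra of dimension $d^2$ over $F$. Through its action on $D^r$, the group $G_r=\GL_r(D)$ embeds in the Siegel Levi subgroup of a symplectic group. Let $\wG_r$ be the restriction to $G_r$ of Matsumoto's $m$-fold cover, \cite{Mat}. Its effective degree is $n=m/\gcd(m,2d)$, and every $n$ occurs. For $D=F$ these are the covers that appear in \cite{K1,K2}. A genuine cuspidal representation of $\wG_r(\A)$ has Satake parameters in $\GL_{rd}(\C)$. Hence two such representations $\tau$ and $\pi$, of any ranks, have a partial Rankin--Selberg $L$-function $L^S(s,\tau,\pi)=L^S(s,\tau\times\pi^\vee)$. In this paper we establish the analytic theory of these $L$-functions.

For linear quasi-split groups the Langlands--Shahidi method has two steps. The constant term of an Eisenstein series gives meromorphic continuation. The functional equation then comes from the Whittaker coefficient, by way of the local coefficients, \cite{Sh1,Sh2}. Gan--Gao, \cite{GG}, and Weissman, \cite{We}, asked for an extension of the method to covering groups. Gao carried out the first step in \cite{Gao}. The second step is obstructed by the failure of uniqueness of Whittaker models. As a basis for a local theory, Szpruch introduced in \cite{Sz} the local coefficients matrix for coverings of ${\rm SL}_2$, and used it to write the Plancherel measure as a quotient of $L$-functions. This was developed for principal series of other groups in \cite{GSS}. These matrices have not led to a global functional equation, and for $D\neq F$ there are no Whittaker models on which they could act.

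We show that for $\wG_r$ the second step can be avoided. The Plancherel measures determine the local factors, and constant terms suffice for the functional equation provided that all the ranks are used together. We normalize cuspidal representations to be trivial on the central subgroup $\R_{>0}$, and we write $\Lambda^S(s,\tau,\pi)$ for the product of $L^S(s,\tau,\pi)$ with explicit archimedean $\Gamma$-factors. Our main result, Theorem \ref{main}, states that $\Lambda^S(s,\tau,\pi)$ is entire if $\tau\ne\pi$, that it has finitely many poles, all at integers, if $\tau=\pi$, and that
$$\Lambda^S(s,\tau,\pi)=\varepsilon\, C^{1/2-s}\prod_{v\in S}\gamma(s,\tau_v,\pi_v)\cdot\Lambda^S(1-s,\pi,\tau).$$
Here $|\varepsilon|=1$, the constant $C>0$ comes from Haar measures, and the $\gamma$-factors are local invariants which factor the Plancherel measure in the way predicted by Langlands,
$$\mu(s,\tau_v,\pi_v)=\gamma(s,\tau_v,\pi_v)\,\gamma(-s,\pi_v,\tau_v).$$
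We do not express $\varepsilon$ as a product of local constants.

Two other global results are needed for the proof. Theorem \ref{smo} gives multiplicity one and strong multiplicity one for the cuspidal spectrum of $\wG_r$. Theorem \ref{pole} is the analog of the theorem of Jacquet and Shalika, \cite{JS}. It says that the first pole of $L^S(s,\tau,\tau)$ is simple and lies at a positive integer $l$, and that each Satake parameter of $\tau$ is a union of strings
$$\{yq^{(l-1)/2},\,yq^{(l-3)/2},\dots,yq^{-(l-1)/2}\},\qquad q^{-1/2}<|y|<q^{1/2}.$$
This is the shape predicted by a Shimura lift to the discrete spectrum of $\GL_{rd}$. The same theorem gives the existence of the Speh representations attached to $\tau$. As a local application we show in Corollary \ref{red} that the cuspidal reducibility points are integers.

For $m=1$ these results are known. They go back to \cite{JS,Sh1,MW1} when $D=F$, and in general they follow from the global Jacquet--Langlands correspondence, \cite{Ba,BR}. For the covers of $\GL_r$ of Kazhdan and Patterson, \cite{KP}, comparisons of trace formulas give a correspondence with the linear group when $r=2$, \cite{Fl}, under local conditions, \cite{FK}, or under conditions on the degree, \cite{Me}. The integral representations of Suzuki, Ginzburg and Kaplan, \cite{Su,Gi,K1,K2}, take the existence of Speh representations, or the pole needed to construct them, as a hypothesis, apart from low rank or low degree. We know of no earlier results of this kind for covers of higher degree when $D\ne F$.

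We now describe the proof. The constant term involves $c(s)=\Lambda^S(s)/\Lambda^S(s+1)$. The functional equation of the Eisenstein series only shows that the quotient of the two sides of the desired identity is periodic. We prove that this quotient is constant as soon as $\Lambda^S$ has finitely many poles, and that the local factors are then forced to exist. To control the poles in the left half plane we induce from $\pi$ and from the Speh representation built out of $k$ copies of $\tau$. The product of the $k$ functions $c$ telescopes, and a pole far to the left produces a square integrable automorphic form which is not unitary.

This requires the first pole $\delta$ of $L^S(s,\tau,\tau)$ to be an integer. In the linear case one learns this from the Rankin--Selberg integral. Here Landau's lemma gives only $\delta>0$, and closing this gap is the main difficulty. We first show by counting that $\delta=1$ for a large family of auxiliary representations $\pi$. The twists of $\tau$ by these have functional equations, which force certain sums of their coefficients to be large. The large sieve inequality shows that this cannot happen for the whole family unless $\delta>1/2$. A second application of the same argument shows that $\delta$ is an integer.

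Several ingredients are borrowed. The construction of Speh representations as residues is due to Jacquet, \cite{Ja}, and the poles of $L$-functions of pairs were studied together with the residual spectrum by M{\oe}glin and Waldspurger, \cite{MW1}. Our large sieve is modelled on that of Duke and Kowalski, \cite{DK}, and the bound \eqref{edge} is a weak form of a theorem of X.~Li, \cite{XLi}. Families of twists were used to constrain Satake parameters by Luo, Rudnick and Sarnak, \cite{LRS}.

Section \ref{covers} collects the local facts that we need. In Section \ref{constant} we prove multiplicity one and a criterion for the functional equation. Speh representations are treated in Section \ref{speh} and the first pole in Section \ref{first}. Section \ref{last} contains the main theorem, and ends with a remark on the limits of the method.

\section{General notation}

We keep $F,m,D,d,n$ as above and put $f=[F:\mathbb Q]$. We call $rd$ the degree of $G_r$ and of its representations. We write $s=\sigma+it$, and for a meromorphic function $h$ we put $h^*(s)=\overline{h(\bar s)}$.

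We regard a finite multiset of non-zero complex numbers as an element $X=\sum X(y)\,y$ of the group ring $\Z[\C^\times]$. An element of this ring is \emph{effective} if $X(y)\ge0$ for all $y$, and \emph{symmetric} if $X(1/\bar y)=X(y)$ for all $y$. We put $\deg X=\sum X(y)$ and we denote the complex number $\sum X(y)y^j$ by $\tr_jX$. When a finite place $v$ is understood, $q=q_v$ is the order of its residue field, and we use the elements of the group ring
$$\br{x}=q^{x/2}-q^{-x/2},\qquad [k]_x=\br{kx}/\br{x}=q^{(k-1)x/2}+q^{(k-3)x/2}+\dots+q^{-(k-1)x/2}\qquad(x>0).$$
Note that $\br{x}$ is not a zero divisor.

Let $S$ be a finite set of finite places. For families $X=(X_v)$ and $Y=(Y_v)$ indexed by the finite places outside $S$, put
$$L(s,X,Y)=\exp\Bigl(\sum_{v}\sum_{j\ge1}\frac{\tr_jX_v\,\overline{\tr_jY_v}}{j\,q_v^{js}}\Bigr).$$
Let $\delta(X)$ be the abscissa of convergence of the series $\log L(s,X,X)$. By Cauchy--Schwarz, $\log L(s,X,Y)$ converges absolutely for $2\sigma>\delta(X)+\delta(Y)$. We have
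\begin{equation}\label{abs}
\delta([k]_xX)=\delta(X)+(k-1)x,\qquad |y|^2\le q_v^{\delta(X)}\ \text{ whenever }X_v(y)\neq0.
\end{equation}
The inequality holds because $\limsup|\tr_jX_v|^{1/j}$ is the largest modulus in the support of $X_v$. Suppose that all the $X_v$ are effective and symmetric of degree $N\ge1$. The product of the elements of $X_v$ has modulus one, so by Newton's identities $\max_{j\le N}|\tr_jX_v|$ is bounded below. Hence
\begin{equation}\label{newton}
\delta(X)\ge 1/N.
\end{equation}

\section{The covering groups}\label{covers}

\subsection{Cuspidal representations}

Let $V_r$ be $D^r$, viewed as an $F$-space. Then $G_r\subset\GL(V_r)\subset{\rm Sp}(V_r\oplus V_r^*)$, and $\wG_r$ is the pullback of the $m$-fold cover of the last group, both locally and over $\A$. It inherits splittings over $G_r(F)$, over $G_r(F_\infty)$, over unipotent radicals and over almost all the standard maximal compact subgroups $K_v$. Since symplectic groups are perfect, the blocks $\wG_{r_1},\dots,\wG_{r_k}$ of a standard Levi subgroup commute in the cover, and a permutation matrix acts by permuting them. Thus a genuine irreducible representation of a Levi subgroup is an ordinary tensor product. We denote normalized parabolic induction by $\times$, and we put
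$$\tau[s]=\tau\otimes|\Nrd|^{s/n}.$$

A \emph{cuspidal representation} of $\wG_r$ will mean an irreducible space of genuine cusp forms on $G_r(F)\R_{>0}\backslash\wG_r(\A)$. Here $\R_{>0}$ is embedded diagonally in the center of $G_r(F_\infty)$. Every unitary genuine cuspidal automorphic representation is of the form $\tau[it]$ with such a $\tau$. Our reference for Eisenstein series is \cite{MW2}, which is written for covering groups.

Call a finite place \emph{good} if it does not divide $6m$, if $D$ is split there, and if the embeddings above are integral there with respect to a fixed maximal order. Fix one good place $v_0$. Throughout, $S$ is a finite set of finite places which contains $v_0$ and all the places that are not good, and outside of which the representations under discussion are unramified. A set of representations has \emph{bounded level} if one compact open subgroup fixes a non-zero vector in each of them.

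\subsection{Satake parameters}

Let $v$ be good and let $N=rd$. Then $\wG_r(F_v)$ is the Brylinski--Deligne cover of $\GL_N(F_v)$ attached to the quadratic form $d\sum x_i^2$. The center of the covering torus is the inverse image of the $n^{th}$ powers. Fix a lift $z_1$ of ${\rm diag}(\varpi^n,1,\dots,1)$, the same one for all $r$, and let $z_1,\dots,z_N$ be its conjugates under permutation matrices. An irreducible unramified genuine representation is a constituent of the principal series attached to an unramified genuine character $\chi$ of this center, \cite{Mc}. Its \emph{Satake parameter} is the multiset $\{\chi(z_i)\}$.

We denote the Satake parameter of $\tau_v$ by $A_v(\tau)$. That of $\tau_v[s]$ is $q^{-s}A_v(\tau)$, and parameters add under induction. Changing $z_1$ multiplies all the parameters at $v$ by one root of unity, so
$$L^S(s,\tau,\pi)=L(s,A(\tau),A(\pi)),\qquad \delta(\tau)=\delta(A(\tau))$$
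do not depend on this choice. For the moment $\delta(\tau)$ may depend on $S$. By \cite[Proposition 11.3]{BD}, $z_iz_j^{-1}$ is the element $\tilde h_\alpha(\varpi^n)$, $\alpha=e_i-e_j$, which enters the Gindikin--Karpelevich formula of \cite{Mc,Gao}. So in terms of Satake parameters this formula is the same as for $\GL_N$.

\begin{lem}\label{unitary}
Let $X$ be the Satake parameter of a unitary representation. Then $X$ is symmetric and is supported in $|y|\le q^{N/2}$. Moreover,
\begin{equation}\label{sign}
(\br1X)(y)\ge0\ \text{ for }|y|>1,\qquad (\br1X)(y)\le0\ \text{ for }|y|<1.
\end{equation}
\end{lem}
\begin{proof}
The Bernstein presentation, see \cite{GGK}, together with the choice of the $z_i$, identifies the genuine Iwahori--Hecke algebra with the Iwahori--Hecke algebra of $\GL_N(F_v)$. In both algebras the adjoint of $T_w$ is $T_{w^{-1}}$ and the adjoint of $\theta_y$ is $T_{w_0}\theta_{-w_0y}T_{w_0}^{-1}$. Indeed, it suffices to check the latter for dominant $y$, where it follows from the multiplication of double cosets whose lengths add. Thus $X$ is the parameter of a unitary spherical module of the linear Hecke algebra, and by \cite{BM} of a unitary representation of $\GL_N(F_v)$. By Tadi\'c's classification, \cite{Ta}, $X$ is symmetric and is a sum of terms $y[k]_1$ with $q^{-1/2}<|y|<q^{1/2}$. Finally, $\br1y[k]_1=yq^{k/2}-yq^{-k/2}$.
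\end{proof}

\begin{lem}\label{gap}
Let $X\ne0$ be effective and symmetric, and let $q^\theta$ be the largest modulus in its support. Let $x>0$ and suppose that $(q^{x/2}+q^{-x/2})X$ satisfies \eqref{sign}. Then $x\le1+2\theta$. If $X=[l]_1Y$, where $Y$ is effective, symmetric and supported in $|y|<q^{1/2}$, then $x\le l$.
\end{lem}
\begin{proof}
For the first assertion put $l=1$ and $Y=X$. In both cases
$$\br1(q^{x/2}+q^{-x/2})X=q^{(l+x)/2}Y+q^{(l-x)/2}Y-q^{(x-l)/2}Y-q^{-(l+x)/2}Y.$$
Suppose that the assertion fails. Take $y$ in the support of $Y$, of smallest modulus in the first case and of largest modulus in the second. Then $q^{(x-l)/2}y$ has modulus greater than $1$, and this modulus lies strictly between those occurring in the second term and those occurring in the first. So its coefficient is negative, contrary to \eqref{sign}.
\end{proof}

\subsection{Plancherel measures}\label{plan}

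Let $v$ be any finite place and let $\tau_v,\pi_v$ be irreducible and genuine. Let
$$M_v(s,\tau_v,\pi_v):\tau_v[s_1]\times\pi_v[s_2]\to\pi_v[s_2]\times\tau_v[s_1],\qquad s=s_1-s_2,$$
be the standard intertwining operator. Using mutually inverse Weyl representatives, define the Plancherel measure by
$$M_v(-s,\pi_v,\tau_v)M_v(s,\tau_v,\pi_v)=\mu(s,\tau_v,\pi_v)^{-1}.$$
We use the following results of Harish-Chandra. For covering groups see \cite{Li,KS,He} and Savin's appendix to \cite{Tang}.
\begin{enumerate}
\item $\mu$ is a non-zero rational function of $q^{-s}$. If $\tau_v$ and $\pi_v$ are unitary then $\mu\ge0$ on $i\R$, so that $\mu^*(-s)=\mu(s)$.
\item $\mu(s,\tau_v,\pi_v)=\prod\mu(s,\rho,\rho')$, where $\rho$ and $\rho'$ run over the cuspidal supports of $\tau_v$ and $\pi_v$.
\item For cuspidal $\rho$ and $\rho'$, the zeros of $\mu(s,\rho,\rho')$ have order at most two and occur only where $\rho[s]\cong\rho'$.
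\item Let $\rho$ be unitary and cuspidal. For real $x\neq0$, $\rho[x]\times\rho$ is reducible if and only if $\mu(s,\rho,\rho)$ has a pole at $x$. If $\mu(0,\rho,\rho)=0$ then this happens for some pair $\pm x$.
\end{enumerate}
It follows that, as a function of $q^{-s}\in\C^\times$,
\begin{equation}\label{count}
\mu(s,\tau_v,\pi_v)\ \text{ has at most as many zeros as poles.}
\end{equation}

\section{The constant term}\label{constant}

\subsection{Intertwining operators}

Let $\tau$ and $\pi$ be cuspidal, of degrees $N$ and $N'$. At a complex place, $\tau$ is the subquotient containing the minimal $K$-type of a principal series of $\GL_N(\C)$, induced from characters $(z/|z|)^{k_i}(z\bar z)^{a_i}$. Since $\tau$ is unitary, the $\re a_i$ are bounded in terms of $N$, and the multiset of pairs $(k_i,a_i)$ is stable under $a\mapsto-\bar a$. Let $\|\tau\|$ be $1$ plus the largest of the $|k_i|$ and $|a_i|$ over all complex places. With $(k'_j,a'_j)$ the data of $\pi$, let $\beta$ run over the $fNN'/2$ numbers
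$$\beta=n\bigl(a_i-a'_j+|k_i-k_j'|/2\bigr)$$
obtained from all the complex places and all $i,j$. Put
$$\Lambda^S(s,\tau,\pi)=L^S(s,\tau,\pi)\prod_\beta\Gamma(s+\beta).$$
Exchanging $\tau$ and $\pi$ replaces $\Lambda^S$ by $(\Lambda^S)^*$. We drop $\tau$ and $\pi$ from the notation when they are clear, and we define
$$c^S(s)=\frac{L^S(s)}{L^S(s+1)},\qquad c(s)=\frac{\Lambda^S(s)}{\Lambda^S(s+1)}=c^S(s)\prod_\beta(s+\beta)^{-1}.$$

Call a vector in a globally induced representation \emph{basic} if it is spherical at the finite places outside $S$ and lies in the minimal $K$-type at each complex place. That $K$-type has multiplicity one in the principal series, and the operator attached to a root acts on it by a constant multiple of the corresponding $(s+\beta)^{-1}$, \cite{Du}. Combining this with the Gindikin--Karpelevich formula, the global operator $M(s)=M(s,\tau,\pi)$ acts on basic vectors by
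\begin{equation}\label{factor}
\kappa\,c(s)\bigotimes_{v\in S}M_v(s).
\end{equation}
Here $|\kappa|>0$ depends only on the groups and the Haar measures. In particular, $c$ and $L^S$ are meromorphic. The relation $M(-s,\pi,\tau)M(s,\tau,\pi)=1$ becomes
\begin{equation}\label{crude}
c(s)\,c^*(-s)=C\prod_{v\in S}\mu(s,\tau_v,\pi_v).
\end{equation}
Both products are non-negative on $i\R$, so $C$ is positive and depends only on the groups and the measures.

For $v\in S$ we shall use \emph{open cell sections}. Such a section is supported on $\widetilde Pw\mathcal U$, where $\mathcal U$ is a small compact open subgroup of the unipotent radical, and it is equal to a fixed unit vector $\xi$ on $w\mathcal U$. The value at $1$ of its image under $M_v(s)$ is ${\rm vol}(\mathcal U)\xi$, for every $s$. The same construction applies to the longest intertwining operator for any number of blocks.

\begin{lem}\label{ms}
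Fix $\sigma_1>0$ and let $0\le\sigma\le\sigma_1$. If $\tau=\pi$ then $\|M(s)\|$ and $c(s)$ are $O(1+\sigma/|t|)$. If $\tau$ and $\pi$ are orthogonal, or have different degrees, then they are $O(1)$. The constants are uniform for representations of given degrees and bounded level. In particular, the poles of $M(s)$ in $\sigma\ge0$ are real and simple, and there are none in the second case. Every pole of $c$ is a pole of $M$ on basic vectors.
\end{lem}
\begin{proof}
Let $\varphi$ be a unit vector. By the Maass--Selberg relation, \cite[IV.2--IV.3]{MW2}, the square of the norm of the truncated Eisenstein series is a positive multiple of
$$\frac{e^{2\sigma H}-e^{-2\sigma H}\|M(s)\varphi\|^2}{2\sigma}+\frac{\operatorname{Im}\bigl(e^{2itH}(\varphi,M(s)\varphi)\bigr)}{t},$$
where $H$ is a fixed large truncation parameter. Hence $x=e^{-2\sigma H}\|M(s)\varphi\|$ satisfies $x^2\le1+2\sigma x/|t|$. In the second case $M(s)\varphi$ is orthogonal to $\varphi$, or belongs to another parabolic subgroup. The last term is then absent and $x\le1$.

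Now apply \eqref{factor} to a basic vector with open cell sections at $S$, and evaluate at $1$ at these places. The sections and their images are fixed by an open subgroup which depends only on the level, so evaluation at $1$ is bounded in terms of the norm. This gives $|c(s)|\ll\|M(s)\varphi\|$.
\end{proof}

\subsection{Multiplicity one}

\begin{lem}\label{landau}
The function $c^S(s,\tau,\tau)$ is holomorphic and non-zero for $\sigma>\delta(\tau)$. Both $c^S(s,\tau,\tau)$ and $c(s,\tau,\tau)$ have a simple pole at $\delta(\tau)$, and $\delta(\tau)>0$.
\end{lem}
\begin{proof}
We have
$$\log c^S(s,\tau,\tau)=\sum_{v,j}\frac{1-q_v^{-j}}{j}\,|\tr_jA_v(\tau)|^2q_v^{-js}.$$
This series and its exponential have non-negative coefficients and abscissa $\delta(\tau)$, which is positive by \eqref{newton}. By Landau's lemma $c^S$ has a pole there. Hence so has $c$, and by Lemma \ref{ms} both poles are simple.
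\end{proof}

\begin{thm}\label{smo}
Let $\tau$ and $\pi$ be cuspidal representations of $\wG_r$. If $\tau_v\cong\pi_v$ for almost all $v$, then $\tau=\pi$ as spaces of cusp forms.
\end{thm}
\begin{proof}
Otherwise we may replace $\pi$ by its projection to the orthogonal complement of $\tau$ and assume that the two are orthogonal. For large $S$ we have $c^S(s,\tau,\pi)=c^S(s,\tau,\tau)$. So $c(s,\tau,\pi)$ has a pole at $\delta(\tau)>0$. This contradicts Lemma \ref{ms}.
\end{proof}

From now on the second case of Lemma \ref{ms} is simply the case $\tau\ne\pi$.

\subsection{A criterion for the functional equation}

For $\delta>0$ define the meromorphic functions
$$L_\delta(s)=\prod_{j\ge0}c^S(s+j\delta),\qquad \Lambda_\delta(s)=L_\delta(s)\prod_\beta\delta^{s/\delta}\,\Gamma\Bigl(\frac{s+\beta}{\delta}\Bigr).$$
Then $\Lambda_\delta(s)/\Lambda_\delta(s+\delta)=c(s)$, the function $\Lambda_\delta$ is holomorphic and non-zero for $\sigma\gg0$, and $\Lambda_1=\Lambda^S$.

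Let $h$ be a product of rational functions of $p^{-s}$, for various primes $p$. Put
$$\ord^\delta_sh=\sum_{j\in\Z}\ord_{s+j\delta}h,$$
and call $h$ \emph{$\delta$-balanced} if this vanishes for all $s$.

\begin{lem}\label{gamma}
Let $h$ be a $\delta$-balanced rational function of $q^{-s}$ which is non-negative on $i\R$. There are a unique $Q>0$ and a unique $P(s)=\prod_i(1-\alpha_iq^{-s})$, having no zero in common with $P^*(\delta-s)$, such that
\begin{equation}\label{gammaform}
\gamma(s)=Q^{\delta/2-s}\frac{P(s)}{P^*(\delta-s)}\qquad\text{satisfies}\qquad h(s)=\frac{\gamma(s)}{\gamma(s+\delta)}=\gamma(s)\gamma^*(-s).
\end{equation}
\end{lem}
\begin{proof}
The order of $\gamma$ at $s$ has to be $e(s)=\sum_{j\ge0}\ord_{s+j\delta}h$. Since $h$ is balanced, $e$ has finite support modulo $2\pi i/\log q$. Since also $h^*(-s)=h(s)$, we have $e(\delta-\bar s)=-e(s)$. Let $P$ have as divisor the positive part of $e$. Then $h$ and
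$$P(s)P^*(-s)\big/\bigl(P(s+\delta)P^*(\delta-s)\bigr)$$
have the same divisor. Their quotient is a monomial in $q^{-s}$ which is positive on $i\R$, hence a positive constant $Q^\delta$.
\end{proof}

For a rational prime $p$ let $\mu_p$ be the product of the $\mu(s,\tau_v,\pi_v)$ over the $v\in S$ above $p$.

\begin{prop}\label{criterion}
Suppose that $\Lambda_\delta(s,\tau,\pi)$ has finitely many poles. Then every $\mu_p$ is $\delta$-balanced. If $\gamma_p$ is attached to $\mu_p$ by Lemma \ref{gamma}, then there is a constant $\varepsilon$ of modulus one such that
$$\Lambda_\delta(s)=\varepsilon\,C^{1/2-s/\delta}\prod_p\gamma_p(s)\cdot\Lambda_\delta^*(\delta-s).$$
\end{prop}
\begin{proof}
Put $g(s)=\Lambda_\delta(s)/\Lambda^*_\delta(\delta-s)$. By \eqref{crude}, $g(s)/g(s+\delta)=C\prod_p\mu_p(s)$. Hence, for a given $s$ and large $J$,
\begin{equation}\label{ends}
\sum_p\ord^\delta_s\mu_p=\ord_{s-J\delta}\,g-\ord_{s+J\delta}\,g=\ord_{s-J\delta}\Lambda_\delta+\ord_{\delta-s-J\delta}\Lambda^*_\delta .
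\end{equation}
Both terms on the right are non-negative. Fix $p$ and replace $s$ by $s+2\pi ik/\log p$, $k\in\Z$. This does not change $\ord^\delta_s\mu_p$. For $p'\ne p$ it makes $\ord_s^\delta\mu_{p'}$ vanish for all but finitely many $k$, because $\log p/\log p'$ is irrational. Therefore $\ord^\delta_s\mu_p\ge0$ for all $s$. The sum of these numbers over $s$ modulo $\delta$ and $2\pi i/\log p$ is at most $0$, by \eqref{count}. So $\mu_p$ is balanced, and both terms on the right of \eqref{ends} vanish.

Let $\varepsilon(s)=g(s)C^{s/\delta-1/2}\prod_p\gamma_p(s)^{-1}$. This function has period $\delta$. We have just seen that its order at $s+J\delta$ is zero for large $J$, so it has no zeros and no poles. Also $\varepsilon(s)\varepsilon^*(\delta-s)=1$. Thus $\log|\varepsilon|$ is harmonic, periodic in $\sigma$, and odd under $\sigma\mapsto\delta-\sigma$. It has an expansion
\begin{equation}\label{sine}
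\log|\varepsilon(s)|=\sum_{k\ge1}\bigl(u_ke^{2\pi kt/\delta}+u'_ke^{-2\pi kt/\delta}\bigr)\sin(2\pi k\sigma/\delta).
\end{equation}

Write $\Lambda_\delta(s)=\Lambda_\delta(s+J\delta)\prod_{j=0}^{J-1}c(s+j\delta)$. By Lemma \ref{ms} and Stirling's formula, $\Lambda_\delta$ decays exponentially in the strip $0\le\sigma\le\delta$. After multiplication by a polynomial it is bounded there. So in this strip $\varepsilon$ is a quotient of two bounded holomorphic functions with the same zeros. Removing their common Blaschke product, we see that $\log|\varepsilon|$ is a difference of two positive harmonic functions. The map $z=e^{\pi is/\delta}$ takes the strip to the upper half plane, where a positive harmonic function is $O((1+|z|^2)/\operatorname{Im}z)$. Hence
$$\log|\varepsilon(s)|\ll e^{\pi|t|/\delta}/\sin(\pi\sigma/\delta).$$
Since $|\sin(2\pi k\sigma/\delta)|\le2k\sin(\pi\sigma/\delta)$, the $k^{th}$ coefficient in \eqref{sine} is $O_k(e^{\pi|t|/\delta})$. This forces $u_k=u_k'=0$.
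\end{proof}

\begin{remark}\label{uniform}
Fix $\tau$, $S$ and $\delta$, and let $\pi$ vary over representations of given degree and bounded level to which Proposition \ref{criterion} applies. Then the polynomials $P$ in the factors $\gamma_p$ have bounded degree, and the numbers $|\alpha_i|$ and $Q$ are bounded above and below. Indeed, for $v\in S$ the $\pi_v$ lie in finitely many Bernstein components, and their cuspidal exponents are bounded because they are unitary. So $\mu_p$ is a product of boundedly many functions taken from a finite list, translated by numbers with bounded real part. The claim follows from the construction in Lemma \ref{gamma}.
\end{remark}

\section{Speh representations}\label{speh}

Throughout this section $\tau$ is cuspidal of degree $N$, we write $\delta=\delta(\tau)$, and we assume that $\delta>1/2$. We show in Section \ref{first} that this assumption always holds.

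\subsection{Existence}

\begin{lem}\label{nopole}
On vectors which are spherical outside $S$, $M(s,\tau,\tau)$ is holomorphic for $\sigma\ge2\delta$.
\end{lem}
\begin{proof}
A pole $x$ in the right half plane is real. The residue of the Eisenstein series at $x$ is square integrable and has Satake parameters $(q^{x/2}+q^{-x/2})A_v(\tau)$, so Lemma \ref{gap} applies. Let $q^{\theta_v}$ be the largest modulus in $A_v(\tau)$. By \eqref{abs}, $2\theta_v\le\delta$. If $\delta>1$ we get $x\le1+\delta<2\delta$.

Suppose that $\delta\le1$. If $\theta_v=1/2$ then $\delta=1$ and the Euler factor of $c^S$ at $v$ has a pole at $1$. All the Euler factors are at least $1$ for real $s>\delta$, and the pole of $c^S$ is simple. So this happens for at most one $v$. At any other place Lemma \ref{gap}, with $l=1$, gives $x\le1<2\delta$.
\end{proof}

Fix $k\ge1$ and put $x_i=(\frac{k+1}2-i)\delta$ for $1\le i\le k$. Put $R(\lambda)=\prod_{i=1}^{k-1}(\lambda_i-\lambda_{i+1}-\delta)$.

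\begin{lem}\label{exist}
There is a non-zero square integrable automorphic form, with cuspidal support $\tau[x_1]\otimes\dots\otimes\tau[x_k]$, whose Satake parameters outside $S$ are $[k]_\delta A_v(\tau)$.
\end{lem}
\begin{proof}
Let $E(\lambda,\varphi)$ be the Eisenstein series attached to a basic vector $\varphi$ in $\tau[\lambda_1]\times\dots\times\tau[\lambda_k]$. Its cuspidal components are the $M(w,\lambda)\varphi$, for $w\in S_k$. The operator $M(w,\lambda)$ is a product of the operators $M(\lambda_i-\lambda_j,\tau,\tau)$ over the inversions $i<j$ of $w$. At $\lambda=x$ the factors with $j=i+1$ have at most simple poles, and the others are holomorphic by Lemma \ref{nopole}.

The singularities of $E$ are those of its cuspidal components, so $R(\lambda)E(\lambda,\varphi)$ is holomorphic at $x$. Only a permutation which inverts all the pairs $(i,i+1)$ contributes to its value there, and this is the longest element $w_0$. Take open cell sections at $S$. By \eqref{factor}, a suitable value of $R(\lambda)M(w_0,\lambda)\varphi$ is a non-zero constant times
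$$R(\lambda)\prod_{i<j}c(\lambda_i-\lambda_j,\tau,\tau).$$
By Lemma \ref{landau} this does not vanish at $x$. The only exponent is $(x_k,\dots,x_1)$, so the form is square integrable by Langlands' criterion, \cite[I.4.11]{MW2}.
\end{proof}

\subsection{Poles in the left half plane}

\begin{prop}\label{left}
Let $\pi$ be cuspidal of degree $N'$ and put $\alpha=N'/(kN+N')$. Let $s_0$ have real part $\sigma_0$ with $0<\sigma_0<\delta/(2\alpha)$, and put $z_0=s_0-(k-1)\delta/2$. Assume that $z_0\ne0$ or that $\tau\neq\pi$. If
$$\frac{\Lambda_\delta(z,\tau,\pi)}{\Lambda_\delta(z+k\delta,\tau,\pi)}=\prod_{j=0}^{k-1}c(z+j\delta,\tau,\pi)$$
has a pole at $z_0$, then $z_0$ is real and
\begin{equation}\label{relation}
k\delta-\delta(\pi)=2\sigma_0(1-2\alpha).
\end{equation}
\end{prop}
\begin{proof}
Let $E(\lambda,\varphi)$ be the Eisenstein series attached to a basic vector $\varphi$ in
$$\tau[\lambda_1]\times\dots\times\tau[\lambda_k]\times\pi[\lambda_{k+1}],$$
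with open cell sections at $S$. Consider the line
$$\lambda_i=x_i+\alpha s\quad(i\le k),\qquad \lambda_{k+1}=-(1-\alpha)s,$$
on which $\R_{>0}$ acts trivially. As in Lemma \ref{exist}, $R(\lambda)E(\lambda,\varphi)$ is holomorphic at a generic point of this line. Let $\mathcal E(s)$ be its restriction to the line. Its cuspidal components come from the $k+1$ permutations which reverse the order of the copies of $\tau$. We index them by the number $j$ of copies of $\tau$ which precede $\pi$. The component $j=k$ is holomorphic in $s$.

A suitable value of the component $j=0$ is a non-zero constant times $\prod_ic(s+x_i,\tau,\pi)$, so this component has a pole at $s_0$. Its first block is $\pi[-(1-\alpha)s]$, while the first block of every other component is $\tau[x_k+\alpha s]$. These are different at $s_0$, since $z_0=s_0+x_k$. So the pole is not cancelled, and $\mathcal E$ has a pole at $s_0$. Let $\phi$ be its leading Laurent coefficient.

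The exponents of $\phi$ come from the components with $j<k$. For these we add up the real parts of the exponents of an initial run of blocks, each weighted by its degree. A proper initial run contains $i$ copies of $\tau$, with $i\le k-1$. The sum is
$$-Ni\bigl(\tfrac12(k-i)\delta-\alpha\sigma_0\bigr)\qquad\text{or}\qquad -N(k-i)\bigl(\tfrac12 i\delta+\alpha\sigma_0\bigr),$$
according as the run omits $\pi$, in which case $i\ge1$, or contains it. Both numbers are negative. By Langlands' criterion $\phi$ is square integrable.

The Casimir eigenvalue of $\phi$ is therefore real. Since $\tau$ and $\pi$ are unitary and trivial on $\R_{>0}$, it is the sum of a real number and a non-zero real multiple of $s_0^2$. As $\sigma_0>0$, it follows that $s_0$ is real. Next, the Satake parameters
$$q^{-\alpha s_0}[k]_\delta A_v(\tau)+q^{(1-\alpha)s_0}A_v(\pi)$$
of $\phi$ are symmetric. This means that
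$$\br{2\alpha s_0}[k]_\delta A_v(\tau)=\br{2(1-\alpha)s_0}A_v(\pi).$$
For fixed $x>0$ we have $\tr_j\br{x}\asymp q^{jx/2}$, uniformly in $q$ and $j$. Comparing abscissas we find $2\alpha s_0+k\delta=2(1-\alpha)s_0+\delta(\pi)$.
\end{proof}

\begin{cor}\label{finite}
For every cuspidal $\pi$, the function $\Lambda_\delta(z,\tau,\pi)$ has finitely many poles. It is entire if $\pi\ne\tau$ and $\delta(\pi)\le\delta$.
\end{cor}
\begin{proof}
By Lemma \ref{ms} the poles in $\re z>0$ are real and finite in number, and there are none if $\pi\neq\tau$. Given $z_0$ with $\re z_0\le0$, choose $k\ge2$ such that $0<\sigma_0\le\delta/2$. Then $\re(z_0+k\delta)>(k+1)\delta/2$, and \eqref{relation} implies that $(k-1)\delta<\delta(\pi)$. So all the poles lie in a bounded real interval, and in the second case there are none.
\end{proof}

\subsection{A factorization of the Satake parameters}

Put $\nu(X)=\sum X(y)\log_q|y|$. Then $\nu(XY)=\nu(X)\deg Y+\nu(Y)\deg X$, and $\nu$ vanishes on symmetric elements.

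\begin{prop}\label{structure}
The number $\delta$ is rational. Write $\delta=a/b$ in lowest terms. Then $a$ divides $N$, and there is a family $X$ of effective symmetric elements such that
$$A_v(\tau)=[a]_{1/b}X_v\quad(v\notin S),\qquad \delta(X)=1/b.$$
\end{prop}
\begin{proof}
Fix $v$ and write $A=A_v(\tau)$. Given $y$, and $k$ odd and large, the coefficient of $y$ in $\br1[k]_\delta A$ is the sum of the coefficients of $\br1A$ over the coset $yq^{\delta\Z}$. Every coset has elements of modulus greater than $1$ and elements of modulus less than $1$. By Lemma \ref{exist} and \eqref{sign}, all these sums vanish. Hence
\begin{equation}\label{Aprime}
\br1A=\br\delta A'
\end{equation}
for some $A'\in\Z[\C^\times]$. Applying $\nu$ gives $N=\delta\deg A'$. So $\delta=a/b$ with $a$ dividing $N$.

Write $[a]$ and $[b]$ for $[a]_{1/b}$ and $[b]_{1/b}$. Dividing \eqref{Aprime} by $\br{1/b}$ gives $[b]A=[a]A'$. Since $a$ and $b$ are coprime, there are Laurent polynomials $u,u'$ in $q^{1/2b}$, with integer coefficients that do not depend on $v$, such that $u[a]+u'[b]=1$. Put
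\begin{equation}\label{Xdef}
X_v=uA+u'A'.
\end{equation}
Then $A=[a]X_v$ and $A'=[b]X_v$. The element $X_v$ is symmetric because $A$ and $[a]$ are, and $\delta(X)=1/b$ by \eqref{abs}.

By \eqref{abs} again, the support of $X_v$ lies in $q^{-1/2b}\le|y|\le q^{1/2b}$. Let $y$ be in this support, with $|y|\ge1$. No $yq^{i/b}$ with $i\ge1$ is in the support. Hence $X_v(y)$ is the coefficient of $yq^{(a-1)/2b}$ in $A$, and is non-negative. By symmetry $X_v$ is effective.
\end{proof}

\section{The first pole}\label{first}

\subsection{An auxiliary family}

Fix $S$ and $r$ with $N=rd\ge2$, and put $B=fN^2/2$.

\begin{prop}\label{family}
For every large $T$ there is a set $\mathcal F(T)$ of $\lfloor T^{B+1/2}\rfloor$ cuspidal representations $\pi$ of $\wG_r$ with the following properties. They are unramified outside $S$, their level is bounded independently of $T$, and they satisfy $\|\pi\|\le T$ and $\delta(\pi)=1$. Moreover, for every $\eta>0$,
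\begin{equation}\label{edge}
L^S(1+\eta,\pi,\pi)\ll_\eta T^\eta .
\end{equation}
\end{prop}
\begin{proof}
We begin with a bound which holds for all $\pi$ of bounded level with $\|\pi\|\le T^2$. By Lemma \ref{ms}, $c^S(s,\pi,\pi)\ll T^{O(1)}/|t|$ on the circle with center $\delta(\pi)+\eta$ and radius $\eta/2$. Multiply by the quadratic polynomial which vanishes at the two real points of this circle, and use the maximum principle. We obtain $c^S(\delta(\pi)+\eta)\ll_\eta T^{O(1)}$, and hence
\begin{equation}\label{log}
\log L^S(\delta(\pi)+\eta,\pi,\pi)\ll_\eta\log T.
\end{equation}
If $\delta(\pi)=1$ this implies \eqref{edge}. Indeed, the terms of $\log L^S(1+\eta)$ with $q_v^j\le J$ contribute $O_J(1)$. The others contribute at most $J^{-\eta/2}\log L^S(1+\eta/2)$, which is at most $\eta\log T$ if $J$ is large in terms of $\eta$.

We now choose an anti-genuine test function $h=\bigotimes h_v$. On $G_r(F_\infty)/\R_{>0}$, a group of dimension $2B-1$, put $h_\infty(\exp \xi)=T^{2B-1}h_0(T\xi)$ for a fixed bump function $h_0$. At $v_0$ take the inflation to $K_{v_0}$ of a cuspidal character of the finite group $\GL_N$. Then $h$ annihilates the orthogonal complement of the cusp forms. At the other places of $S$ take the idempotent of a small compact open subgroup over which the cover splits. At one place $v_1\notin S$ take the spherical function whose Satake transform is
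\begin{equation}\label{killer}
\prod_{b=1}^{N-1}\prod_{i\ne j}(1-q^{1/b}y_i/y_j).
\end{equation}
It is supported in $|\Nrd|=1$. At all the remaining places take the unit of the spherical Hecke algebra.

Fix a compact set $\Omega$ of positive measure which injects into the automorphic quotient, and put
$$w(\pi)=\int_\Omega\sum_\varphi|(\pi(h)\varphi)(x)|^2\,dx,$$
where $\varphi$ runs over an orthonormal basis of $\pi$. Then
\begin{equation}\label{kernel}
W:=\sum_\pi w(\pi)=\int_\Omega\sum_{\gamma\in G_r(F)}(h*\check h)(x^{-1}\gamma x)\,dx,\qquad \check h(g)=\overline{h(g^{-1})}.
\end{equation}
A contributing $\gamma$ has bounded denominators and satisfies $|\Nrd\gamma|_v=1$ at all finite places. By the product formula it lies within $O(1/T)$ of $1$ at infinity. So $\gamma=1$, and
$$W={\rm vol}(\Omega)\|h\|_2^2\asymp T^{2B-1}.$$

Fix a small $\epsilon>0$. Let $\mathcal P$ be the set of finite places $v\notin S\cup\{v_1\}$ with $T^\epsilon\le q_v\le 2T^\epsilon$. For $v\in\mathcal P$ let $\phi_v$ be the spherical function with Satake transform $\sum y_i$. It is supported over $K_vz_1K_v$, which has volume at least $q^{n(N-1)}$, and it has modulus $q^{-n(N-1)/2}$ there. Thus $\|\phi_v\|_2\ge1$. Replace $h_v$ by $\phi_v$ in \eqref{kernel}. The denominators of $\gamma$ are now $T^{O(\epsilon)}$, so again only $\gamma=1$ contributes. Summing over $v$ we get
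$$\sum_\pi w(\pi)Y(\pi)\ge W\,\#\mathcal P,\qquad Y(\pi)=\sum_{v\in\mathcal P}|\tr_1A_v(\pi)|^2 .$$
By Lemma \ref{unitary}, $Y(\pi)\le T^{O(\epsilon)}$. So the $\pi$ with $Y(\pi)\ge\#\mathcal P/2$ have total weight at least $WT^{-O(\epsilon)}$.

Let $\Delta=1-\sum \xi_i^2$, where the $\xi_i$ form an orthonormal basis of the archimedean Lie algebra adapted to the Cartan decomposition. It acts on each $K$-type of $\pi$ by a scalar, which is $\gg\|\pi\|^2$ and is at least the Casimir eigenvalue of the $K$-type. Using \eqref{kernel} with $h*\Delta^j$ in place of $h$, we find
$$\sum_\pi w(\pi)\|\pi\|^{4j}\ll_j T^{4j}W.$$
So the total weight of the $\pi$ with $\|\pi\|>T^{1+\epsilon}$ is negligible.

Next we bound a single weight. A representation of $U(N)$ with highest weight $O(J)$ has dimension $O(J^{N(N-1)/2})$ and weight multiplicities $O(J^{(N-1)(N-2)/2})$. There are $O(J^{N-1})$ such representations with a given central character. As $\pi_\infty$ is a subquotient of a principal series, $\Delta$ has $O(J^{fN(N-1)/2})$ eigenvalues up to $J^2$ on it. If $\varphi$ is a unit eigenvector with eigenvalue $\omega$, then $\|\pi_\infty(h_\infty)\varphi\|\ll_j(T^2/\omega)^j$ for all $j\ge0$. The finite part of $\pi(h)$ has bounded norm, and it has bounded rank by uniform admissibility. Hence
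$$w(\pi)\le\|\pi(h)\|_{HS}^2\ll T^{fN(N-1)/2}\le T^{B-2}.$$
We conclude that there are at least $T^{B+1-O(\epsilon)}$ representations $\pi$ with
$$w(\pi)>0,\qquad \|\pi\|\le T^{1+\epsilon},\qquad Y(\pi)\ge\#\mathcal P/2\gg T^\epsilon/\log T.$$

For such a $\pi$, \eqref{log} gives $Y(\pi)\ll_\eta T^{\epsilon(\delta(\pi)+\eta)}\log T$. So $\delta(\pi)>N/(N+1)$ once $T$ is large. By Proposition \ref{structure}, $\delta(\pi)=a/b$ with $a\le N$, and therefore $b\le a$. If $b<a$, then $A_{v_1}(\pi)$ contains two elements with quotient $q^{1/b}$. Then \eqref{killer} vanishes at $\pi$, and $w(\pi)=0$. Hence $\delta(\pi)=1$. It remains to take $\epsilon$ small and to replace $T$ by $T^{1/(1+\epsilon)}$.
\end{proof}

\subsection{A large sieve inequality}

Put $Z=T^{2B+1/2}$. Let $X$ be a fixed effective family with $0<\delta(X)<\infty$. For an integer $j\ge0$ and real $U$ define
$$I_j(y,\pi)=\frac1{2\pi i}\int_{(\sigma)}L(s,X,A(\pi))\,(s-iU)^je^{(s-iU)^2}y^s\,ds,\qquad\sigma\gg0 .$$

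\begin{lem}\label{sieve}
For $y\asymp Z$ and every $\eta>0$ we have, uniformly in $U$,
$$\sum_{\pi\in\mathcal F(T)}|I_j(y,\pi)|^2\ll_{j,\eta} Z^{1+\delta(X)+3\eta}.$$
\end{lem}
\begin{proof}
Let $\lambda$ run over the families $(\lambda_v)_{v\notin S}$ of partitions, almost all empty. Put ${\rm N}\lambda=\prod q_v^{|\lambda_v|}$, and let $s_\lambda(X)$ be the product of the Schur polynomials $s_{\lambda_v}(X_v)$. Cauchy's identity gives
$$L(s,X,Y)=\sum_\lambda s_\lambda(X)\overline{s_\lambda(Y)}\,{\rm N}\lambda^{-s}.$$
Let $V_j(x)=\frac1{2\pi i}\int s^je^{s^2}x^{-s}ds$. This is a polynomial in $\log x$ times $e^{-(\log x)^2/4}$, and $V_0>0$. Then $I_j(y,\pi)$ is the inner product of the sequences
$$\xi=\Bigl(\frac{V_j({\rm N}\lambda/y)}{V_0({\rm N}\lambda/y)^{1/2}}\Bigl(\frac y{{\rm N}\lambda}\Bigr)^{iU}s_\lambda(X)\Bigr)_\lambda,\qquad e_\pi=\Bigl(V_0({\rm N}\lambda/y)^{1/2}s_\lambda(A(\pi))\Bigr)_\lambda .$$
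Since $V_j(x)^2/V_0(x)\ll x^{-\delta(X)-\eta}$, we have $\|\xi\|^2\ll Z^{\delta(X)+\eta}$. Also
$$(e_\pi,e_{\pi'})=\frac1{2\pi i}\int_{(\sigma)}L^S(s,\pi,\pi')e^{s^2}y^s\,ds .$$
By \eqref{edge} and Cauchy--Schwarz, $L^S(s,\pi,\pi')\ll T^\eta$ for $\sigma\ge1+\eta$. In particular $(e_\pi,e_\pi)\ll Z^{1+2\eta}$. If $\pi\ne\pi'$, then by Lemma \ref{ms} the function $L^S(s)=c^S(s)L^S(s+1)$ is holomorphic for $\sigma\ge\eta$, and it is $O((T+|t|)^BT^\eta)$ there. Moving to $\sigma=\eta$ we get $(e_\pi,e_{\pi'})\ll T^BZ^{2\eta}$. Since $T^B\,\#\mathcal F(T)\le Z$, the Gram matrix of the $e_\pi$ has norm $O(Z^{1+2\eta})$. The lemma follows.
\end{proof}

\subsection{Integrality}

\begin{prop}\label{half}
Let $\tau$ be cuspidal. Let $X=A(\tau)$, or suppose that $\delta(\tau)>1/2$ and let $X$ be the family of Proposition \ref{structure}. In both cases $\delta(X)>1/2$.
\end{prop}
\begin{proof}
Take $N=rd$ larger than the degree of $\tau$, and let $\pi\in\mathcal F(T)$. All the implied constants below are independent of $T$ and $\pi$. We write $A=A(\tau)$, and we abbreviate $L(s,Y,A(\pi))$ to $L(s,Y)$.

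\smallskip
\emph{The functional equation.} Since $\delta(\pi)=1$, Corollary \ref{finite} applies with the roles of $\tau$ and $\pi$ exchanged. So $\Lambda^S(s,\tau,\pi)$ has finitely many poles, and Proposition \ref{criterion} with $\delta=1$ gives a functional equation for $L(s,A)$. In the second case Corollary \ref{finite} and Proposition \ref{criterion} apply also with $\delta=\delta(\tau)$. By \eqref{Aprime} we have $L_\delta(s+\frac{\delta-1}2)=L(s,A')$. Thus, for $(Y,\delta)=(A,1)$, and in the second case also for $(Y,\delta)=(A',\delta(\tau))$,
\begin{equation}\label{feY}
L(s,Y)=\gamma(s,Y)L^*(1-s,Y),\qquad
\gamma(s,Y)=\varepsilon\,Q^{1/2-s}\frac{P(s)}{P^*(1-s)}\prod_{\beta'}\frac{\Gamma((1-s+\overline{\beta'})/\delta)}{\Gamma((s+\beta')/\delta)}.
\end{equation}
Here $\beta'=\beta+\frac{\delta-1}2=O(T)$, the real parts of the $\beta'$ are bounded below, and there are $\delta fN\deg Y/2$ of them. By Remark \ref{uniform}, $Q\asymp1$ and $P$ is a product of boundedly many factors $1-\alpha p^{-s}$, with $p$ below $S$ and $|\alpha|\asymp1$. Since $\tau\ne\pi$, Lemma \ref{ms} shows that $L(s,Y)$ is holomorphic and of polynomial growth for $\sigma\ge1/2$. By \eqref{feY} it is a meromorphic function of finite order.

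In the second case, \eqref{Xdef} expresses $L(s,X)$ as a fixed product of integral powers of real translates of $L(s,A)$ and $L(s,A')$. The identity $u[a]+u'[b]=1$ is preserved when $q^{1/2b}$ is replaced by its inverse in $u$ and $u'$. Hence so is \eqref{Xdef}. It follows that
$$L(s,X)=\gamma(s,X)L^*(1-s,X),$$
where $\gamma(s,X)$ is the corresponding product of translates of $\gamma(s,A)$ and $\gamma(s,A')$. Further,
$$L\bigl(s+\tfrac{a-1}{2b},A\bigr)=\prod_{i=0}^{a-1}L(s+i/b,X).$$
For $\sigma\ge1/2$ the factors with $i\ge1$ are holomorphic and non-zero, because $\delta(X)=1/b$ and $\delta(\pi)=1$. So in both cases $L(s,X)$ has finite order, it is holomorphic for $\sigma\ge1/2$, and its poles are among those of $\gamma(s,X)$.

\smallskip
\emph{The size on the left.} Define $U$ by $U^{fN\deg X}=Z$. Since $\deg X<N$, we have $T=o(U)$. Fix a large constant $K$. Let $\Phi(s)$ be the product of the following factors: the factors $1-\alpha p^{-s}$ which occur, up to monomials, in the denominator of $\gamma(s,X)$, and a factor $(s-z)/U$ for each pole $z$ with $|\re z|\le K+2$ of each $\Gamma$-function in its numerator. There are boundedly many factors, and each $z$ is $O(T)$. The function $\Phi(s)L(s,X)$ is holomorphic for $\sigma\ge-K-2$.

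Let $\sigma=-K'$, with $K'\in\{K-1,K,K+1\}$. On this line $L^*(1-s,X)$ and all the factors $1-\alpha p^{-s}$ have modulus $\asymp1$. A quotient of $\Gamma$-functions in \eqref{feY} has modulus
$$\bigl|\Gamma\bigl(z+(1-2\sigma)/\delta\bigr)\big/\Gamma(z)\bigr|,\qquad z=(s+\beta')/\delta .$$
Suppose that $|t-U|\le U/2$. By Stirling's formula, $|\gamma(s-x,Y)|\asymp U^{fN(1/2-\sigma+x)\deg Y}$ for each of the real shifts $x$ which occur. In the product $\gamma(s,X)$ the numbers $\deg Y$ add up to $\deg X$, and the numbers $x\deg Y$ add up to $\nu(X_v)=0$. Hence
\begin{equation}\label{size}
|\Phi(s)L(s,X)|\asymp Z^{1/2+K'}\qquad(\sigma=-K',\ |t-U|\le U/2).
\end{equation}
On the whole line the left side is at most $(U+|t|)^{O(1)}$.

\smallskip
\emph{Comparison with the large sieve.} Put
$$I(y,\pi)=\frac1{2\pi i}\int_{(K)}\Phi(s)L(s,X)e^{(s-iU)^2}y^s\,ds.$$
By the Phragm\'en--Lindel\"of principle we may move the line of integration to $\sigma=-K'$. Plancherel's formula and \eqref{size} then give
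$$\int_0^\infty|I(y,\pi)|^2\,(y/Z)^{2K'}\,\frac{dy}y\asymp Z$$
for all three values of $K'$. Let $H>1$ and consider the integral with $K'=K$. By the estimate for $K+1$ the range $y>HZ$ contributes $O(Z/H^2)$. By the estimate for $K-1$ the same holds for $y<Z/H$. So for a large constant $H$,
$$\int_{Z/H}^{HZ}|I(y,\pi)|^2\,\frac{dy}y\gg Z .$$

Now $\Phi(s)$ is a linear combination, with bounded coefficients, of the functions $(s-iU)^jk^{-s}$, where $(j,k)$ runs over a finite set which is independent of $\pi$ and $T$. So $I(y,\pi)$ is the same combination of the $I_j(y/k,\pi)$. Summing over $\pi$ and using Lemma \ref{sieve} we obtain
$$T^{B+1/2}\,Z\ll Z^{1+\delta(X)+3\eta}.$$
Letting $T\to\infty$ and then $\eta\to0$, we find that
$$\delta(X)\ge\frac{B+1/2}{2B+1/2}>\frac12. \qedhere$$
\end{proof}

\begin{thm}\label{pole}
Let $\tau$ be a cuspidal representation of degree $N$. There is a divisor $l=l(\tau)$ of $N$, independent of $S$, with the following properties.
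\begin{enumerate}
\item $L^S(s,\tau,\tau)$ converges absolutely for $\sigma>l$ and has a simple pole at $s=l$.
\item For $v\notin S$ we have $A_v(\tau)=[l]_1X_v$, where $X_v$ is effective, symmetric and supported in $q^{-1/2}<|y|<q^{1/2}$.
\item For every $k\ge1$ there is a non-zero square integrable automorphic form with cuspidal support $\tau[\frac{(k-1)l}2]\otimes\tau[\frac{(k-3)l}2]\otimes\dots\otimes\tau[-\frac{(k-1)l}2]$ and with Satake parameters $[kl]_1X_v$.
\end{enumerate}
In particular, $l=1$ as soon as a single $A_v(\tau)$ is supported in $|y|<q^{1/2}$.
\end{thm}
\begin{proof}
By the first case of Proposition \ref{half}, $\delta(\tau)>1/2$. By the second case, $b=1$ in Proposition \ref{structure}. So $l=\delta(\tau)$ is a divisor of $N$, and $A_v(\tau)=[l]_1X_v$. If $S$ is enlarged, the new abscissa is again an integer. It is at most $l$, and by \eqref{abs} and \eqref{newton} it exceeds $l-1$. So $l$ does not depend on $S$.

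The first and third assertions follow from Lemmas \ref{landau} and \ref{exist}. By \eqref{abs}, $X_v$ is supported in $|y|\le q^{1/2}$. If equality occurred, the Euler factor of $c^S$ at $v$ would have a pole at $l$. Since $c^{S\cup\{v\}}$ also has a pole there, the pole of $c^S$ would not be simple.
\end{proof}

\section{The functional equation}\label{last}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $\tau$ and $\pi$ be cuspidal representations of $\wG_r$ and $\wG_{r'}$.
\begin{enumerate}
\item If $\tau\ne\pi$ then $\Lambda^S(s,\tau,\pi)$ is entire. The poles of $\Lambda^S(s,\tau,\tau)$ are among the integers $j$ with $1-l(\tau)\le j\le l(\tau)$.
\item For every finite place $v$, the Plancherel measure $\mu(s,\tau_v,\pi_v)$ is $1$-balanced. Let $\gamma(s,\tau_v,\pi_v)$ be the factor attached to it by Lemma \ref{gamma}, with $\delta=1$. Then
$$\mu(s,\tau_v,\pi_v)=\gamma(s,\tau_v,\pi_v)\,\gamma(-s,\pi_v,\tau_v).$$
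\item With $C$ as in \eqref{crude}, there is a constant $\varepsilon$ of modulus one such that
$$\Lambda^S(s,\tau,\pi)=\varepsilon\,C^{1/2-s}\prod_{v\in S}\gamma(s,\tau_v,\pi_v)\cdot\Lambda^S(1-s,\pi,\tau).$$
\end{enumerate}
\end{thm}
\begin{proof}
For the first assertion we may assume that $l=l(\tau)\ge l(\pi)$. By Gauss' multiplication formula, $\Lambda^S(s)$ is a constant multiple of $\prod_{j=0}^{l-1}\Lambda_l(s+j)$. If $\tau\ne\pi$, this is entire by Corollary \ref{finite}.

If $\tau=\pi$ we have to show that $\Lambda_l(z)$ has no poles other than $0$ and $l$. As in Lemma \ref{nopole}, a pole $x>0$ of $M(s,\tau,\tau)$ on basic vectors satisfies the hypothesis of Lemma \ref{gap}. By Theorem \ref{pole} we get $x\le l$. So $l$ is the only pole of $\Lambda_l$ in $\re z\ge l$. For $-l/2<\re z<l$ and $z\ne0$ we use Proposition \ref{left} with $k=2$. Here $\alpha=1/3$, and \eqref{relation} would give $\sigma_0=3l/2$, which is out of range. For $\re z\le-l/2$ we argue as in Corollary \ref{finite}.

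Proposition \ref{criterion} now applies, with $\delta=1$, to every pair of cuspidal representations. Let $v$ lie above $p$. Choose a Hecke character $\chi$ of finite order which is trivial at $v$ and highly ramified at the other places $v'$ above $p$. Consider the pair $(\tau\otimes\chi\circ\Nrd,\pi)$, with a set of places that contains all those above $p$. Comparing central characters, we see that no member of the cuspidal support of $\tau_{v'}\otimes\chi_{v'}\circ\Nrd$ is an unramified twist of a member of the cuspidal support of $\pi_{v'}$. So the Plancherel measures at the places $v'$ have no zeros. Their product with $\mu(s,\tau_v,\pi_v)$ is balanced, and therefore has as many zeros as poles. By \eqref{count} they have no poles either. Hence $\mu(s,\tau_v,\pi_v)$ is balanced. Since $\mu(s,\pi_v,\tau_v)=\mu^*(s,\tau_v,\pi_v)$, the factorization is \eqref{gammaform}.

Finally, the quotient of $\gamma_p$ by the product of the $\gamma(s,\tau_v,\pi_v)$, over the $v\in S$ above $p$, has no zeros or poles. So it is a constant times $Q^{-s}$ for some $Q>0$. It has period $1$, and it has modulus one on $\sigma=1/2$. Hence it is a constant of modulus one, and the third assertion follows from Proposition \ref{criterion}.
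\end{proof}

\subsection{A reducibility result}

Let $\mathcal D$ be a central division algebra over a $p$-adic field which contains the $m^{th}$ roots of unity. It is of the form $D_v$ for suitable $F$, $D$ and $v$. So the following result applies to the covers of all the groups $\GL_r(\mathcal D)$, and $p$ may divide $m$. For Kazhdan--Patterson covers of $\GL_r$ the reducibility point is an input of the classification in \cite{KLZ}, and it is studied in \cite{Zou} through the metaplectic correspondence.

\begin{cor}\label{red}
Let $v$ be a finite place and let $\rho$ be a unitary genuine irreducible cuspidal representation of $\wG_r(F_v)$. Then $\mu(s,\rho,\rho)$ has the factorization \eqref{gammaform} with $\delta=1$. If $x$ is real and $\rho[x]\times\rho$ is reducible, then $x\in\Z$.
\end{cor}
\begin{proof}
In \eqref{kernel} take for $h_v$ the complex conjugate of a matrix coefficient of $\rho$, restricted to $|\Nrd|=1$, and take idempotents at the other finite places. For large $T$ the sum is positive. So there is a cuspidal $\tau$ such that $\tau_v$ is an unramified twist of $\rho$. By Theorem \ref{main}, $\mu(s,\rho,\rho)$ is $1$-balanced. A reducibility point $x\ne0$ is a pole of this function, so $x+\Z$ contains a zero. All the zeros lie on $i\R$.
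\end{proof}

\subsection{A remark on other groups}

The method does not determine the argument of $\varepsilon$, since $c(s)$ is unchanged when $\Lambda^S$ is multiplied by a constant. We have also used throughout that the blocks of a Levi subgroup commute in the cover, and so we have not treated the covers of \cite{KP}.

For symplectic and orthogonal groups one can again induce from Speh representations of growing size. However, the constant term then involves a second $L$-function, and its zeros may cancel the pole used in Proposition \ref{left}. We do not know how to exclude this. For exceptional groups there is no tower of growing rank. Thus, for these groups, our results leave the question of Gan--Gao and Weissman open.

\end{document}
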